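# Equilibrium crystal shapes of the large-$q$ Potts model up to the melting point

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equilibrium crystal shape of the three-dimensional $q$-state Potts model is determined rigorously for large $q$, at all temperatures up to and including the melting point. The crystal is a cube with rounded edges and corners. We obtain the rounding, and the outline of the true facets, with an error that vanishes on the scale of the rounding itself. The limit shapes form a one-parameter family, governed by two monotone surfaces that enclose a molten layer. The Ising shape is one end of this family, and at the melting point the rounding is exactly twice as large. In between, the facet boundary is the first zero of a basic Bessel function.

## I. INTRODUCTION

A large droplet of one phase inside another takes the shape of least surface free energy at given volume. This equilibrium crystal shape (ECS) follows from the surface tension by the Wulff construction. A cusp in the surface tension produces a facet, whose outline is set by the free energy of a step. The facet disappears at the roughening temperature, where that free energy vanishes.

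For the cold three-dimensional Ising model much is known. Ground-state interfaces are lozenge tilings, and their entropy rounds the corners of a cube [1]. Cerf and Kenyon [2] proved that this gives the ECS as $T\to0$, also for the random-cluster model at fixed $q$. Facets exist and are shaped by the step free energy [3,4]. Recently Laslier and Lubetzky [5] obtained the fluctuations of tilted interfaces.

The Potts model has spins $\sigma_x\in\{1,\dots,q\}$, called colors, and Hamiltonian
$$\mathcal H=-\sum_{\langle x,y\rangle}\delta(\sigma_x,\sigma_y).$$
It is ordered when the inverse temperature $\beta$ exceeds the melting point $\beta_m(q)$. Bikker, Barkema and van Beijeren [6] simulated its ECS for $q=2,3,4,6$, and found roughening transitions that approach the melting point as $q$ grows. For large $q$ they argued heuristically that the crystal stays faceted and nearly cubic until it melts, with the surface tension of the Ising model.

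Rigorous work on three-dimensional Potts interfaces has concentrated on flat ones. These are rigid deep in the ordered phase [7,8]. At $\beta_m$ and large $q$ the disordered phase wets them [9], Antonov's rule holds, and the order–disorder interface is rigid [10]. In two dimensions this wetting is understood for all $q>4$ [11]. I know of no published determination of the three-dimensional crystal near melting.

Here the surface tension in all directions and the step free energy are determined on the whole range $\beta\ge\beta_m$. This proves the faceting predicted in Ref. [6], and shows that the surface tension proposed there fails when $\beta-\beta_m$ stays bounded. The expansion of Ref. [2] for the Potts model is recovered as one end of a family.

Section II states the result. Section III treats the bulk, and Sec. IV reduces general interfaces to monotone ones. Section V gives the surface tension and Sec. VI the facets. A discussion closes the paper.

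## II. DESCRIBING THE ECS

Put
$$v=e^\beta-1,\qquad K=\ln v,\qquad z=q/v^3 .$$
We use the joint measure of spins and bonds, in which bonds may be open only between equal spins and each open bond has weight $v$. Its bond marginal is the random-cluster measure. We use freely the FKG inequality and monotonicity in $\beta$ and in boundary conditions [12].

For large $q$ it is known that $\beta_m=\frac13\ln q+O(q^{-1/3})$ [13]. Hence for all $q$, all large $\beta\ge\beta_m$, and an absolute constant $C$,
$$z\le 1+C/v. \tag{1}$$

Let $n=(a,b,1)$ with rational $a,b\ge0$, and take the box $\{0,\dots,N\}^2\times\{-H,\dots,H-1\}$ with $aN,bN$ integers. Freeze its surface spins to 1 where $n\cdot x>0$ and to 2 elsewhere. Let $\rho$ be the partition function divided by the one with all surface spins equal to 1, counting only bonds with an interior end. Equivalently, $\rho$ is the wired random-cluster probability that no open path joins the two parts of the surface. The surface tension, in units of $k_BT$, is
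$$\tau(n)=-\lim N^{-2}\ln\rho,\qquad N\to\infty,\quad H-(a+b)N\to\infty .$$

The limit exists, and its homogeneous extension is convex and has cubic symmetry [14,15]. The subadditivity argument behind this tiles a large box with translates of a small one and closes the seams. It gives, for every box,
$$\rho\le\exp\big(-\tau(n)N^2+C\beta|n|_1N\big). \tag{2}$$
Thus $\tau(n)$ is an infimum of continuous nondecreasing functions of $\beta$, and is right-continuous in $\beta$.

The ECS is the Wulff shape $W=\{x:x\cdot n\le\tau(n)\text{ for all }n\}$. Its top face is $\{x\in\mathbb R^2:x\cdot m\le\kappa(m)\text{ for all }m\}$, where
$$\kappa(m)=\inf_{t>0}\frac{\tau(tm,1)-\tau(e_3)}{t}$$
is the step free energy. This face is a facet if $\kappa(m)>0$ for all $m\ne0$.

The limit shapes are built from the following entropy. Let $d\in\{2,3\}$, let $n=(a_1,\dots,a_{d-1},1)$ be positive and rational, and let $0\le\zeta\le1$. Consider maps
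$$\eta:\{1,\dots,N\}^{d-1}\times\mathbb Z\to\{-1,0,1\}$$
that are nondecreasing in every coordinate and equal $\operatorname{sign}(n\cdot x)$ where $|n\cdot x|>R$. Such a map is a pair of monotone height functions $f\le g$, with the zeros between them. Let $\Xi_{N,R}$ be the sum of $\zeta^{\#\text{zeros}}$ over these maps, with $0^0=1$. Define
$$s_{\zeta,R}(n)=\lim_{N\to\infty}N^{1-d}\ln\Xi_{N,R},\qquad s_\zeta=\sup_R s_{\zeta,R},$$
and extend homogeneously in $n$. The limit exists by submultiplicativity.

At $\zeta=0$ we count lattice paths or lozenge tilings [2,16]:
$$s_0(a,b)=\ln\frac{(a+b)^{a+b}}{a^ab^b},\qquad s_0(n_1,n_2,n_3)=\frac{|n|_1}{\pi}\sum_{i=1}^3\mathcal L\Big(\frac{\pi n_i}{|n|_1}\Big),$$
where $\mathcal L(\theta)=-\int_0^\theta\ln(2\sin u)\,du$. Both functions are continuous and vanish on the boundary of the positive orthant. Two arbitrary surfaces can be ordered by a bounded shift, so
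$$s_1=2s_0 .$$

The function $\zeta\mapsto s_\zeta(n)$ is continuous on $[0,1]$. Indeed, it is nondecreasing and convex in $\ln\zeta$. At 1 it is lower semicontinuous, as a supremum of continuous functions. At 0 we have $s_0\le s_\zeta\le s_0-\ln(1-\zeta)$, by summing freely over the thickness of each column.

**Theorem.** *Take any sequence of pairs $(q,\beta)$ with $q\ge2$, $\beta\ge\beta_m(q)$, $\beta\to\infty$ and $qe^{-3\beta}\to\zeta$. Then $\zeta\in[0,1]$, and $s_\zeta$ extends continuously to the closed positive orthant. Moreover:*

*(a) $\tau(n)=\beta|n|_1-s_\zeta(n)+o(1)$, uniformly over unit vectors $n\ge0$ in $\mathbb R^3$.*

*(b) $\kappa(m)=\beta|m|_1-s_\zeta(m)+o(1)$, uniformly over unit vectors $m\ge0$ in $\mathbb R^2$.*

*(c) Let $\mathcal C^d_\zeta=\{u\in\mathbb R^d:u\cdot n\ge s_\zeta(n)\text{ for all }n\ge0\}$. The crystal $W$ (for $d=3$) and its top facet (for $d=2$) are at Hausdorff distance $o(1)$ from*
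$$\{x\in\mathbb R^d:(\beta-|x_1|,\dots,\beta-|x_d|)\in\mathcal C^d_\zeta\}.$$

*(d) Write $Y=e^{-u_1}$ and $X=e^{-u_2}$. For $\zeta<1$, the set $\mathcal C^2_\zeta$ consists of the points with $Y<1$ and with $X$ at most the smallest positive zero of*
$$J_\zeta(X,Y)=\sum_{k\ge0}\frac{(-X)^k\,\zeta^{k(k-1)/2}}{\prod_{j=1}^k(1-\zeta^j)(1-Y\zeta^{j-1})}. \tag{3}$$
*For $\zeta=1$ it is given by $\sqrt X+\sqrt Y\le1$. Also $\mathcal C_1^3=2\,\mathcal C^3_0$.*

Every sequence with $\beta\ge\beta_m$ and $\beta\to\infty$ has a subsequence of this kind. For $q\to\infty$ the theorem therefore covers the whole ordered range, with $\zeta=\lim e^{-3(\beta-\beta_m)}$. The melting point has $\zeta=1$.

## III. BULK BEHAVIOR FOR LARGE $q$

We assume that $\beta$ is large and $\beta>\beta_m$; equality is recovered by right-continuity. The symbols $C,c$ denote positive absolute constants. The symbol $\varepsilon$ denotes a quantity of the form $Cv^{-c}$, which may be enlarged from line to line. Terms $O(\cdot)$ involving system sizes may depend on $q,\beta,n$.

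Two bonds are adjacent if they lie on a common elementary square. If a subset of $\mathbb Z^d$ and its complement are both connected, the bonds between them form a connected set [17].

Call a site *molten* if all its bonds are closed and its color is at least 3. Call it *solid* otherwise. A *flag* is a closed oriented bond $(x,y)$ with $x$ solid. Let $\partial_+$ be the set of oriented bonds with $\sigma_x=1\ne\sigma_y$, and $\partial_-$ the set with $\sigma_x=2\ne\sigma_y$. All of these are flags.

Given disjoint sets $S_+,S_-,S'$ of oriented bonds and a set $D$ of sites, let $E$ be the event that $S_\pm\subset\partial_\pm$, that $S'$ consists of flags, and that $D$ is molten. With $S=S_+\cup S_-$, its *weight* is
$$w=(v^{-1/2}e^\varepsilon)^{|S|}\,\varepsilon^{|S'|}\,(ze^\varepsilon)^{|D|}.$$

A torus is *admissible* if its sides are multiples of a suitable integer depending on $q$ and $\beta$.

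**Lemma 1.** *On an admissible torus $\mathbb T$, the joint measure $P$ satisfies $P(E)\le w$. Each bond is closed with probability at most $\varepsilon$.*

*Proof.* We first allow an extra factor $e^{\varepsilon|\mathbb T|}$. Divide all configuration weights by $v^{3|\mathbb T|}$, so that the partition function is at least 1. After summing over the colors of molten sites, each such site carries at most $z$, and each flag carries $v^{-1/2}$.

Now sum over the colors of solid clusters.

- A cluster with a flag in $S$ has a prescribed color.
- A solid singleton has two possible colors and six flags.
- Clusters containing a full coordinate circle number at most $|\mathbb T|$ divided by the shortest side. Together they contribute at most $e^{\varepsilon|\mathbb T|}$.
- Any other cluster has $j\ge10$ flags, since five coordinate circles pass through two neighboring sites. By (1), $qv^{-j/2}\le(2v^{-1/5})^j$.

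So every flag outside $S$ costs at most $2v^{-1/5}$. The flags determine the bonds and the molten sites up to two choices, because the state of one bond at a site then fixes the other five. Summing over sets of flags and using (1) gives
$$P(E)\le w\,e^{\varepsilon|\mathbb T|}. \tag{4}$$

The chessboard estimate removes the extra factor. The measure is reflection positive in planes through sites, since the two halves are conditionally independent mirror images. Divide the torus into cubic cells of side $L=\lfloor\varepsilon^{-1/4}\rfloor$, and consider events attached to distinct cells. The estimate [18] bounds the probability of their intersection by a product with one factor per event. That factor is the probability that all mirror copies of the event occur, raised to the power $L^3/|\mathbb T|$.

By averaging, place the grid so that at most a fraction $C/L$ of each of $S,S',D$ touches a grid plane, and discard those elements. Since $z\ge v^{-3}$, this costs at most $e^{CK/L}$ per original element. The mirrored events are again of the form $E$. By (4), each occupied cell therefore contributes its own weight times $e^{\varepsilon L^3}$. There are no more occupied cells than elements, and both $K/L$ and $\varepsilon L^3$ are $O(v^{-c})$. This proves $P(E)\le w$.

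Finally, take any limit of $P$ along growing admissible tori. It dominates the free random-cluster measure, so it has an infinite cluster almost surely, as $\beta>\beta_m$. If the origin is molten, a connected set of flags separates it from that cluster. By the first assertion, an infinite connected set of flags has probability zero, and the Peierls sum over finite ones is at most $\varepsilon$. A closed bond at a solid site is itself a flag. This proves the second assertion on all large enough tori. ∎

By FKG, any $j$ given bonds are all open with probability at least $e^{-\varepsilon j}$. The same holds when some sites are wired.

## IV. COUNTING INTERFACES

Interfaces will be encoded by *marks*: oriented bonds carrying labels from a fixed finite set.

**Lemma 2.** *Fix a bond and $0<t<1$. Consider sets of at most $p$ marks that lie, together with this bond, in some connected set of at most $\ell$ bonds. Their number is at most $(C/t)^{3p}e^{Ct\ell}$.*

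*Proof.* List the marks along a walk around a spanning tree. The successive displacements have total length at most $C\ell$. Now use $\sum_{x\in\mathbb Z^3}e^{-t|x|_1}\le(C/t)^3$ for each displacement. ∎

Let $n=(a_1,\dots,a_{d-1},1)$ be positive, with all $Na_i$ integers. Let $\Omega$ be the quotient of $\mathbb Z^d$ by the vectors $N(e_i-a_ie_d)$, $i<d$. It contains $\nu_i$ lines in direction $i$, where $\nu=N^{d-1}n$. A *labeling* is a map $\xi:\Omega\to\{+,-,0,*\}$ that equals $+$ where $n\cdot x>R$ and $-$ where $n\cdot x<-R$.

**Lemma 3.** *Fix $\delta>0$, put $y=\min(1,ze^\delta)$, and let $\beta\ge\beta_0(\delta)$. To each labeling one can assign a quadruple $(S_+,S_-,S',D)$ with these properties:*

- *every bond of $S\cup S'$ joins different labels;*
- *bonds of $S_\pm$ start at the label $\pm$, and bonds of $S'$ start at a nonzero label;*
- *the sets $S_+,S_-,S'$ are disjoint, and $\xi=0$ on $D$.*

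*The sum $Q$ of $w$ over all distinct quadruples that occur satisfies*
$$Q\le(R+2)^{CN^{d-2}}\exp\big(-(K-\delta)|\nu|_1+s_y(\nu)\big). \tag{5}$$

*Proof.* Lift $\xi$ to $\mathbb Z^d$. Let $U_+$ be the $+$ cluster containing the upper half-space, together with all sites it separates from the lower half-space. Define $U_-$ symmetrically, and let $M$ be the complement of these two disjoint sets. Let $S_\pm$ be the bonds leaving $U_\pm$. Each of $S_+$ and $S_-$ is connected. All sizes below are counted in $\Omega$.

There are two cases.

- If $z\le e^{-\delta}$, let $D$ be the union of the components of $M\cap\{\xi=0\}$ that have a neighbor in $U_+$. Let $S'$ be the bonds from $M\setminus D$ to $U_+\cup D$. Put $\eta=1$ on $U_+$, $\eta=0$ on $D$, and $\eta=-1$ elsewhere.
- If $z>e^{-\delta}$, let $D$ and $S'$ be empty. Put $\eta=\pm1$ on $U_\pm$ and $\eta=0$ on $M$.

The listed properties hold in both cases. Every line contains a bond of $S_+$ and a bond of $S_-$, so
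$$p=|S|+|S'|-2|\nu|_1\ge0 .$$
The variation of $\eta$, meaning the sum over bonds of its absolute increments, is at most $2|\nu|_1+p$.

Now sort $\eta$ into nondecreasing order along every line, first in direction $d$ and then in the other directions. This classical rearrangement is the "Tetris" map used for Ising interfaces in Ref. [5]. Sorting preserves pointwise order and does not increase $\ell^1$ distances between lines. Hence it never increases the variation, and it keeps monotonicity already achieved. It also preserves the number of zeros and the values where $|n\cdot x|>R$. The result $\eta^*$ is monotone in every direction.

We count the quadruples with given $\eta^*$ and $p$ by undoing the sorts. After the first sort, each configuration consists of two graphs of height functions. These are connected and have total size at most $2|\nu|_1+p$. A nonmonotone line has variation at least 4 instead of 2, so such lines carry at most $2p$ jumps in total. Marking these jumps undoes any sort after the first.

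For the first sort, consider a line in direction $d$ with only two bonds of $S\cup S'$. It consists of a ray in $U_-$, a possibly empty interval in $M$, and a ray in $U_+$. In the first case the interval lies in $D$, since its highest site outside $D$ would start a bond of $S'$. So the line is already sorted, and its partition into $U_+,U_-,D,M\setminus D$ can be read off.

The remaining lines carry at most $3p$ bonds of $S\cup S'$. Marking these bonds, with the classes of their ends, recovers the whole partition. The marks lie in two connected sets: $S_-$, and $S_+$ together with the bonds touching $D$.

Base points can be chosen on one fixed line. Lemma 2 therefore bounds the number of quadruples by
$$(R+2)^C(C/t)^{Cp}e^{Ct(|\nu|_1+p+|D|)} .$$
Each has weight at most $(v^{-1/2}e^\varepsilon)^{2|\nu|_1}\varepsilon^p(ze^\varepsilon)^{|D|}$. Take $t$ to be a small multiple of $\min(\delta,1)$, and then $\beta$ large. The sum over $p$ converges, and
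$$Q\le(R+2)^Ce^{-(K-\delta)|\nu|_1}\sum_{\eta^*}y^{\#\text{zeros}} .$$

Classify the $\eta^*$ by their values on the columns where $x_i\equiv0\pmod N$ for some $i<d$. There are at most $(R+2)^{CN^{d-2}}$ classes. Members of one class can be placed independently in the period cells of $\mathbb Z^d$, and the result is monotone. Each class thus contributes at most $e^{s_y(\nu)}$, which proves (5). ∎

## V. ORIENTATION DEPENDENCE OF THE SURFACE TENSION

Let $n=(a,b,1)$ with positive rational $a,b$.

**Upper bound.** Take $R\ge|n|_1$ and wire all sites of the box with $|n\cdot x|>2R$. This can only lower $\rho$. The fully open configuration of the remaining slab has probability at least $e^{-\varepsilon RN^2}$.

Take a monotone $\eta$ counted in $\Xi_{N-1,R}$, and extend it by $1$ and $-1$ on the two parts of the surface. Open exactly the bonds whose ends have the same nonzero value. This disconnects the two parts. It closes $3\#\text{zeros}+|n|_1N^2+O(N)$ bonds and creates one cluster per zero. Its weight relative to the fully open configuration is therefore $z^{\#\text{zeros}}v^{-|n|_1N^2+O(N)}$. Summing over $\eta$ gives
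$$\tau(n)\le K|n|_1-s_{\min(z,1),R}(n)+\varepsilon R. \tag{6}$$

**Lower bound.** Put $H=2(a+b)N$. Assemble $k^2$ mirror copies of the box, with $k$ even, into an admissible torus of sides $kN,kN,2H$. The top and bottom layers of the boxes become neighbors.

Let $G$ be the event that the surfaces of all boxes carry the mirrored frozen spins. Let $G^1$ be the event that all these spins equal 1. Then
$$\frac{P(G)}{P(G^1)}=\rho^{k^2}e^{-\beta k^2N^2+O(k^2N)},\qquad P(G^1)\ge q^{-1}e^{-\varepsilon|n|_1k^2N^2}. \tag{7}$$
The second bound follows by opening a spanning tree of the frozen sites.

On $G$, label a site $+$ if it has color 1, $-$ if it has color 2, $0$ if it is molten, and $*$ otherwise. Each box, unmirrored and extended above and below by its frozen values, gives a labeling of $\Omega$ with $R=O(N)$. Take its quadruple from Lemma 3 and remove the $O(N)$ bonds joining two frozen sites. The quadruples of different boxes are then disjoint. There are also $2k^2N^2$ members of $\partial_+\cup\partial_-$ between the top and bottom layers.

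A union bound and Lemma 1 give
$$P(G)\le e^{-(K-\varepsilon)k^2N^2}\big(e^{O(N)}Q\big)^{k^2}.$$
Insert (5) and (7), and let $N\to\infty$. For $\beta\ge\beta_0(\delta)$ we obtain
$$\tau(n)\ge(K-2\delta)|n|_1-s_y(n). \tag{8}$$
By right-continuity, (6) and (8) also hold at $\beta_m$.

**Proof of (a).** Along the sequence, $K-\beta\to0$ and $z\to\zeta$. Take $R$ large and $\delta$ small, and use continuity in $\zeta$. Then $K|n|_1-\tau(n)\to s_\zeta(n)$ at every positive rational $n$.

These functions are concave on the simplex $\{n\ge0,\ |n|_1=1\}$, so they converge locally uniformly in its interior. By (6) with $R=|n|_1$, and by (8), they lie between $-o(1)$ and $2s_0+o(1)$, uniformly. Since $s_0$ is continuous and vanishes on the boundary, convergence is uniform on the whole simplex and the limit is continuous. ∎

## VI. STEPS AND THE SHAPE OF THE FACETS

Part (a) says nothing about a cusp, because its error does not shrink with the slope. To obtain an error proportional to the slope, we apply reflection positivity again, now in the presence of an interface.

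On the torus of Sec. V, let $F$ be the event that the top layer has color 1 and the bottom layer color 2. Let $F^1$ be the event that both have color 1. Put $\mu=P(\cdot\mid F)$, and let $A=k^2N^2$ be the number of columns.

**Lemma 4.** *For large admissible $k$, if all bonds of $S\cup S'$ are horizontal, then $\mu(E)\le w$.*

*Proof.* The measure $\mu$ is horizontally translation invariant and reflection positive in vertical planes. So it suffices to prove
$$\mu(E)\le w\,e^{\varepsilon A}. \tag{9}$$
The chessboard argument of Lemma 1, with cells of size $L\times L\times2H$, then removes the extra factor.

Recoloring one layer gives
$$P(F)\ge e^{-2\beta A}P(F^1)\ge q^{-1}e^{-(2K+\varepsilon)A}. \tag{10}$$

Now consider a configuration in $E\cap F$, cut open between the top and bottom layers. Around any elementary square, the signed number of bonds of a given component of $\partial_+$ is zero. Hence, for each component, the number of downward minus upward bonds is the same in all columns. These numbers sum to 1. Some component $\Gamma_+$ therefore has a downward bond in every column. Write $|\Gamma_+\setminus S_+|=A+p_+$.

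Mark the members of $\Gamma_+$ that are neither downward nor in $S_+$. There are at most $p_+$ of them. We claim that $S_+$, the marks and one member determine $\Gamma_+$.

Take a square containing a known member. All its bonds in $\partial_+$ belong to $\Gamma_+$, so we know all of them except the downward ones. This determines which corners have color 1, with one apparent exception. In that exception the square is vertical, the known member is horizontal, and the opposite side has either both ends or neither end of color 1. Exactly one of these two options produces an upward bond, so they are distinguished too. The claim follows by exploring $\Gamma_+$ square by square.

By Lemma 2 there are at most $6|\mathbb T|(C/t)^{3p_+}e^{Ct(A+p_++|S|)}$ choices of $\Gamma_+$. Treat a component $\Gamma_-$ of $\partial_-$ symmetrically.

Enlarge $S_+$ by one downward bond of $\Gamma_+$ per column, and $S_-$ by one upward bond of $\Gamma_-$ per column. Add also the $2A$ oriented bonds across the cut. These $4A$ bonds are vertical, so they are new. Put the remaining $p_++p_-$ bonds into $S'$, which then has size at least $(|S'|+p_++p_-)/2$.

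Apply Lemma 1 and sum over $\Gamma_\pm$ with $t=\varepsilon^{1/12}$. After enlarging $\varepsilon$, this gives
$$P(E\cap F)\le C|\mathbb T|^2\,w\,e^{-(2K-\varepsilon)A}.$$
Together with (10), this proves (9) for large $k$. ∎

**Proof of (b).** We start from the identity
$$\frac{P(G)}{P(G^1)}=\mu(G)\cdot\frac{P(F)}{P(F^1)}\cdot\frac1{P(G^1\mid F^1)} \tag{11}$$
and bound its three factors.

For the first, use the labelings of $\Omega$ from Sec. V, but apply Lemma 3 with $d=2$ to each horizontal layer. There are $h=\gcd(aN,bN)$ distinct layers. Each is a two-dimensional quotient with $\nu=(a,b)N^2/h$, and its $R$ is $O(N)$. All bonds so obtained are horizontal. Remove, as before, the $O(N)$ bonds per box that join frozen sites. Lemma 4 and (5) give
$$k^{-2}\ln\mu(G)\le N^2\big[-(K-\delta)(a+b)+s_y(a,b)\big]+O(N\ln N).$$

For the second, freeze two vertical planes of the torus, at a cost $e^{O(kNH)}$, and use (2) in direction $e_3$:
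$$\frac{P(F)}{P(F^1)}\le\exp\big(-(\beta+\tau(e_3))A+O(kNH)\big).$$

For the third, open the at most $4k^2NH$ vertical bonds in the side walls of the boxes. Since $H=2(a+b)N$,
$$P(G^1\mid F^1)\ge e^{-\varepsilon(a+b)A}.$$
This error, too, is proportional to the slope.

Combine these bounds with (7) and (11). Let first $k\to\infty$ and then $N\to\infty$. The result is
$$\tau(a,b,1)-\tau(e_3)\ge(K-2\delta)(a+b)-s_y(a,b).$$
It extends to $\beta_m$ by right-continuity. The right side is homogeneous, so for positive rational $m$,
$$\kappa(m)\ge(K-2\delta)|m|_1-s_y(m). \tag{12}$$

For the converse, let $m=(a,b)$ and $t=1/(bj)$, with an integer $j>2R+1$. In layer $x_3=i$, place a two-dimensional monotone configuration confined to the strip $|(a/b)x_1+x_2+ij|\le R$. These strips are disjoint, so independent choices form a monotone three-dimensional configuration. Inside an $N\times N$ square the strips have total $x_1$-extent $tbN^2+O(N)$. Hence
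$$s_\zeta(tm,1)\ge t\,s_{\zeta,R}(m).$$

The definition of $\kappa$ and part (a) now give
$$\liminf\,\big(K|m|_1-\kappa(m)\big)\ge s_{\zeta,R}(m).$$
Let $R\to\infty$. With (12), this proves convergence at positive rational $m$. Taking $t=1$ in the definition of $\kappa$, part (a) also gives $K|m|_1-\kappa(m)\ge-o(1)$ uniformly. The concavity argument of Sec. V then yields uniform convergence. ∎

**Proof of (c).** The set in (c) is the Wulff shape of $\beta|n|_1-s_\zeta(|n_1|,\dots,|n_d|)$. By (a) or (b), the ratio of $\tau$ or $\kappa$ to this function is $1+o(1/\beta)$, uniformly. Each of the two shapes therefore lies in the other dilated by $1+o(1/\beta)$. Their diameters are $O(\beta)$, which gives the claim. ∎

**Proof of (d).** For $\zeta=0$, the formula for $s_0(a,b)$ gives $X+Y\le1$, in agreement with (3). The statements for $\zeta=1$ follow from $s_1=2s_0$.

Let $0<\zeta<1$. Since $s_\zeta(r,1)\to\infty$ as $r\to\infty$, points of $\mathcal C^2_\zeta$ have $Y<1$.

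A step is a pair of nonincreasing sequences $f\le g$. Give weight $Y^{1/2}$ to each unit drop of either sequence. Summing over drops leaves a transfer operator for the thickness $t=g-f\ge0$:
$$\mathcal T(t,t')=\frac{\zeta^{(t+t')/2}\,Y^{|t-t'|/2}}{1-Y}.$$
It is positive semidefinite, has finite trace, and has positive entries. We claim that its largest eigenvalue $\lambda$ satisfies
$$\ln\lambda=\sup_{r\ge0}\big[s_\zeta(r,1)+r\ln Y\big]. \tag{13}$$

Configurations counted in $\Xi_{N,R}$ at slope $r$ have bounded thickness and total drop $2rN+O(1)$. So $Y^{rN}\Xi_{N,R}=O(\lambda^N)$, which gives one inequality.

Conversely, write $\mathcal T^N(0,0)=\sum_jY^jZ_{N,j}$, where $j$ is the common drop of $f$ and $g$. Such pieces can be concatenated freely, so $Z_{N,j}\le e^{s_\zeta(j,N)}$. Since $s_\zeta\le2s_0$, the terms with $j/N$ above a constant have bounded sum. The top eigenvector is positive, so $\mathcal T^N(0,0)^{1/N}\to\lambda$. This gives the other inequality.

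By (13), $u\in\mathcal C_\zeta^2$ exactly when $X\le1/\lambda$. The number $1/\lambda$ is the smallest positive zero of $\det(1-X\mathcal T)$. For $t_1<\dots<t_k$,
$$\det\big[Y^{|t_i-t_j|/2}\big]=\prod_{i<k}\big(1-Y^{t_{i+1}-t_i}\big).$$
In the Fredholm expansion, the sum over $t_1$ gives $1/(1-\zeta^k)$. The sums over the gaps give, for $j=1,\dots,k-1$,
$$\sum_{l\ge1}\zeta^{jl}(1-Y^l)=\frac{\zeta^j(1-Y)}{(1-\zeta^j)(1-Y\zeta^j)} .$$
Multiplying these factors by $(-X/(1-Y))^k$ yields $\det(1-X\mathcal T)=J_\zeta(X,Y)$. ∎

The series (3) is a basic Bessel function of type ${}_1\phi_1$. Such series are known from the solid-on-solid chain in a field [19] and from the enumeration of skew diagrams [20]. What is new here is that this one describes the Potts facet.

## VII. DISCUSSION AND FUTURE RESEARCH

Since $s_\zeta(m)\le(2\ln2)|m|_1$, part (b) gives an absolute $\beta_0$ such that
$$\kappa(m)\ge(\beta-2)|m|_1>0\qquad(m\ne0)$$
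for every $q\ge2$ and every $\beta\ge\max(\beta_0,\beta_m)$. For large $q$ the six facets therefore survive up to and including the melting point, as Ref. [6] anticipated.

Their shape, however, is not the Ising one. Equation (5) of Ref. [6] assigns to a step the entropy $s_0$, on the ground that other colors are negligible. A step actually consists of two paths enclosing molten sites, each of weight $\zeta$. Since $\lambda$ increases strictly with $\zeta$, the Ising value is correct only when $\zeta=0$. Table I compares the two ends of the family.

**TABLE I.** Limit shapes far from melting and at melting. The last row is the anisotropy of the surface tension per unit area, up to $o(1/\beta)$. Decimals are rounded values of $s_0(1,1,1)/3=(3/\pi)\mathcal L(\pi/3)$ and its double.

| | $\zeta=0$ | $\zeta=1$ |
|---|---|---|
| Interface and step entropy | $s_0$ | $2s_0$ |
| Facet boundary | $X+Y=1$ | $\sqrt X+\sqrt Y=1$ |
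| $111$ relative to $001$ | $\sqrt3\,(1-0.323/\beta)$ | $\sqrt3\,(1-0.646/\beta)$ |

The results are asymptotic. They give no usable value for the smallest $q$ without roughening, and they do not prove the transitions seen numerically for $q\le6$. Both questions remain open here. It would also be interesting to find $s_\zeta$ in closed form for $d=3$ and $0<\zeta<1$, and to decide whether further facets appear close to melting.
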